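\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}

\numberwithin{equation}{subsection}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\ft}{\mathfrak t}

\begin{document}

\begin{abstract}
We consider a compact symplectic manifold of dimension $2n$ with an
effective Hamiltonian action of a torus that fixes exactly $n+1$
points. If the torus has rank at least three, we show that the
isotropy weights, the integral cohomology ring and the Chern classes
are those of the complex projective space or of an odd-dimensional
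quadric. This solves the symplectic Petrie problem for such actions in
all dimensions. The bound on the rank is optimal for this conclusion.
\end{abstract}

\title[Hamiltonian torus actions with minimal fixed point set]
{Hamiltonian torus actions of rank at least three with the minimal
number of fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\setcounter{section}{-1}

\section{Introduction}

A Hamiltonian action of a torus on a compact symplectic manifold of
dimension $2n$ has at least $n+1$ fixed points. This article classifies
the fixed point data of the actions that attain this minimum, when the
torus has rank at least three. The basic examples are the projective
space $\bbP^n$ and, for odd $n$, the smooth quadric
$Q^n \subset \bbP^{n+1}$.

\smallskip

The question originates in Petrie's conjecture \cite{Pe72}, according
to which a homotopy complex projective space with a non-trivial circle
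action has the standard Pontryagin classes. Tolman \cite{To10} proposed
a symplectic counterpart: to determine the cohomology rings and Chern
classes of those Hamiltonian $S^1$-manifolds whose even Betti numbers
are the same as for $\bbP^n$. When the fixed points are isolated, this
condition says exactly that there are $n+1$ of them.

\smallskip

The answer is known in small dimensions. For $n=3$, Tolman found four
possibilities; they are realized by $\bbP^3$, $Q^3$ and the Fano
threefolds $V_5$ and $V_{22}$, see \cite{To10, Mc09}. For $n=4$ and
isolated fixed points, only the data of $\bbP^4$ occur, by work of
Godinho and Sabatini \cite{GS14} and of Jang and Tolman \cite{JT17}.
The results known to us in arbitrary dimension require further
information on the manifold or on the weights. Hattori \cite{Ha85}
assumes that the first Chern class is highly divisible, and Li
\cite{Li23} relates this hypothesis to the presence of a particular
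weight. Morton \cite{Mo11} treats actions of sufficiently large tori
that satisfy the GKM condition, that is, the weights at each fixed
point are pairwise linearly independent.

\smallskip

Here we only assume that a torus $T$ of rank at least three acts
effectively, with $n+1$ fixed points. We show in Theorem
\ref{thm:main} that the weights are those of a linear action on
$\bbP^n$ or on $Q^n$. It follows that the integral cohomology ring and
the Chern classes are standard as well, and that a K\"ahler manifold
with such an action is isomorphic to $\bbP^n$ or $Q^n$ (Corollaries
\ref{cor:ring} and \ref{cor:kahler}). These statements fail in ranks
one and two, see Examples \ref{ex:small}. We do not classify the
actions of these two ranks, nor those with non-isolated fixed points.

\smallskip

The proof uses the fixed loci of subtori. The moment map identifies the
fixed points with a finite set $P$ in a real vector space, and every
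affine subspace spanned by points of $P$ yields a submanifold which
again has the minimal number of fixed points. We call a line
\emph{standard} if the corresponding submanifold has the weights of a
linearly embedded projective space. By comparing weights at two points
of a plane, we show that all edges of the moment polytope are standard
(Proposition \ref{prop:edge}). We then apply this to the plane sections
through a vertex. An extremal argument, of the kind familiar from the
Sylvester--Gallai theorem, shows that at most one line through that
vertex is non-standard (Proposition \ref{prop:vertex}); this is where
the rank is used. As a consequence, the index of the manifold is at
least $n$, and Hattori's method then determines all the weights.

\smallskip

Section 1 collects the properties of minimal Hamiltonian manifolds that
we need. They are essentially due to Hattori and Tolman; we include
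proofs adapted to torus actions. Section 2 contains the two results on
standard lines. In Section 3, we deduce the classification and discuss
examples of small rank.

\smallskip

All manifolds are compact and connected, unless they arise as fixed
loci. We refer to \cite{Ki84} for the Morse theory of moment maps, and
to \cite{GGK02} for equivariant line bundles and localization formulae.

\section{Preliminaries}

\subsection{Minimal Hamiltonian manifolds}
\label{subsec:min}

Let $T$ be a compact torus with Lie algebra $\ft$ and character lattice
$\cX \subset \ft^*$. We write $t^u$ for the element of the group ring
$\bbZ[\cX]$ associated with $u \in \cX$.

A \emph{minimal $T$-manifold} is a symplectic manifold $(M,\omega)$ of
dimension $2n > 0$, equipped with a Hamiltonian $T$-action having
exactly $n+1$ fixed points. The action need not be effective. We denote
by $\mu : M \to \ft^*$ the moment map, and we put
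$$
P := \mu(M^T).
$$
The convex hull of $P$ is the moment polytope $\Delta = \mu(M)$. If the
action is effective, then $\dim \Delta$ is the rank of $T$.

Choose an invariant compatible almost complex structure. The tangent
space at a fixed point $p$ is then a sum of $n$ non-trivial characters,
the \emph{weights at $p$}; they form a multiset $W_p$. Our sign
convention is that the weights point from $\mu(p)$ into $\Delta$. We
say that $\xi \in \ft$ is \emph{generic} if it vanishes on no weight.
Then $\xi \circ \mu$ is a Morse function with critical set $M^T$, and
its index at $p$ is twice the number of $w \in W_p$ such that
$\xi(w) < 0$.

The following lemma is contained in \cite[Sec.~3]{To10}.

\begin{lemma}\label{lem:morse}
Let $M$ be a minimal $T$-manifold, and let $\xi$ be generic. Then
$\xi \circ \mu$ takes distinct values at the fixed points. In
increasing order of these values, the Morse indices are
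$0, 2, \ldots, 2n$.
\end{lemma}

\begin{proof}
Order the fixed points by their critical values, breaking ties
arbitrarily. Then $M$ is obtained, up to homotopy, by attaching
successively $n+1$ cells of even dimension. Since $[\omega]^n \neq 0$,
we have $H^*(M;\bbR) \cong \bbR[y]/(y^{n+1})$ with $y$ of degree $2$.
The cohomology ring of the union of the first $j$ cells is a
$j$-dimensional quotient of this ring, and hence equals
$\bbR[y]/(y^j)$. Thus, the $j$-th point has index $2(j-1)$. As this
holds however the ties are broken, there are no ties.
\end{proof}

In particular, $\mu$ is injective on $M^T$; we identify $M^T$ with $P$.
Also, $H^{2i}(M;\bbZ) \cong \bbZ$ for $0 \leq i \leq n$, and the other
cohomology groups vanish.

We may therefore rescale $\omega$ so that it is the curvature form of a
$T$-equivariant line bundle $L$, and normalize $\mu$ so that $T$ acts
on the fibre $L_p$ with weight $-p$, for all $p \in P$. In particular,
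$P \subset \cX$. \emph{All minimal $T$-manifolds will be normalized in
this way.} We put
$$
x := c_1(L) \in H^2(M;\bbZ).
$$
Then $x$ is $d$ times a generator, for some positive integer
$d = d(M)$. We say that $M$ is \emph{primitive} if $d = 1$. This can
always be achieved by rescaling, but we shall also meet submanifolds
which need not be primitive.

The \emph{index} of $M$ is the rational number $\iota = \iota(M)$ such
that $c_1(M) = \iota x$; it is an integer if $M$ is primitive. The
equivariant class $c_1^T(M) - \iota \, c_1^T(L)$ is pulled back from a
point. Hence there exists $\beta \in \cX \otimes \bbQ$ such that
\begin{equation}\label{eqn:sum}
\sum_{w \in W_p} w = \beta - \iota \, p \qquad (p \in P).
\end{equation}
Comparing the minimum and the maximum of a generic $\xi$, we see that
$\iota > 0$.

\begin{lemma}\label{lem:first}
Let $p$ be a vertex of $\Delta$, and let $q$ be the point of
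$P \setminus \{p\}$ nearest to $p$ on some edge through $p$. Then
$(p-q)/d(M)$ is a weight at $q$, and it is the only weight at $q$ that
is a positive multiple of $p - q$.
\end{lemma}

\begin{proof}
By perturbing a linear form whose minimum set on $\Delta$ is the given
edge, we obtain a generic $\xi$ for which $p$ and $q$ are the lowest
and second lowest points of $P$. By Lemma \ref{lem:morse}, there is a
unique $w \in W_q$ with $\xi(w) < 0$. The union of $p$ and of the
descending manifold of $q$, for an invariant metric, is a topological
$2$-sphere rotated by $T$ with weight $w$ at $q$. If $k$ denotes the
degree of $L$ on this sphere, then $p - q = k w$; thus $k > 0$.
Moreover, the sphere generates $H_2(M;\bbZ)$, so that $k = d(M)$.
\end{proof}

\subsection{Isotropy submanifolds}
\label{subsec:iso}

We keep the notation of Subsec.~\ref{subsec:min}. The next lemma gives
the classical restrictions on weights that arise from fixed loci of
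subgroups; compare \cite[Sec.~2, 3]{To10}.

\begin{lemma}\label{lem:iso}
Let $p \in P$ and $u \in \cX \setminus \{0\}$. Suppose that $a$ of the
weights at $p$ lie in $\bbZ_{>0} \, u$. Then there are at least $a$
points $q \in P$ such that $q - p \in \bbZ_{>0} \, u$ and the multisets
$W_p$, $W_q$ have the same image in $\cX/\bbZ u$.
\end{lemma}

\begin{proof}
Let $N$ be the component through $p$ of the fixed locus of the subgroup
$\ker(u) \subset T$. This is a Hamiltonian $T$-manifold, and its
weights at $p$ are the elements of $W_p$ lying in $\bbZ u$. The
representations of $\ker(u)$ in the fibres of $L$ and of the tangent
bundle of $M$ are constant along $N$. So every $q \in N^T$ satisfies
$q - p \in \bbZ u$, and $W_q \equiv W_p$ modulo $\bbZ u$.

Choose $\xi$ with $\xi(u) < 0$, and let $S$ be the set of points of
$N^T$ below $p$, that is, lying in $p + \bbZ_{>0} \, u$. The class
$\prod_{q \in S} (c_1^T(L) + q)$ on $N$ vanishes at all points of $S$.
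By equivariant Morse theory, its value $\prod_{q \in S} (q - p)$ at $p$
is divisible by the product of the $a$ weights of $N$ at $p$ on which
$\xi$ is negative. Hence $\vert S \vert \geq a$.
\end{proof}

For $p \in P$, we put
$$
V_p := \{ q - p ~\vert~ q \in P, \ q \neq p \}.
$$
For the projective space equipped with a linear action and with
$L = \mathcal{O}(1)$, we have $W_p = V_p$ for all $p$.

Let $\rho$ be a rational ray in $\ft^*$, with primitive generator $u$.
By Lemma \ref{lem:iso}, it contains at least as many elements of $V_p$
as of $W_p$. Since both multisets have $n$ elements, we obtain
\begin{equation}\label{eqn:ray}
\vert W_p \cap \rho \vert = \vert V_p \cap \rho \vert.
\end{equation}
Next, consider the rational function of $t^u$,
\begin{equation}\label{eqn:psi}
\psi_{p,\rho} :=
\frac{\prod_{v \in V_p \cap \rho} (1 - t^v)}
{\prod_{w \in W_p \cap \rho} (1 - t^w)}.
\end{equation}
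Its order at a primitive $k$-th root of unity equals
$$
\vert V_p \cap \bbZ_{>0} \, ku \vert -
\vert W_p \cap \bbZ_{>0} \, ku \vert,
$$
which is non-negative by Lemma \ref{lem:iso}. Moreover, these numbers
all vanish only if $W_p \cap \rho = V_p \cap \rho$, as follows by
descending induction on $k$. This proves:

\begin{lemma}\label{lem:psi}
The function $\psi_{p,\rho}$ is a polynomial in $t^u$ with constant
term $1$. Its degree $D$ satisfies
$$
D \, u = \sum_{v \in V_p \cap \rho} v - \sum_{w \in W_p \cap \rho} w,
$$
and $D = 0$ if and only if $W_p \cap \rho = V_p \cap \rho$.
\end{lemma}

By a \emph{flat} we mean an affine subspace $A \subseteq \ft^*$ of
positive dimension which is spanned by points of $P$. Flats of
dimension $1$ and $2$ will be called \emph{lines} and \emph{planes}.
Let $T_A \subseteq T$ be the subtorus whose Lie algebra is the
annihilator of the direction of $A$.

\begin{lemma}\label{lem:flat}
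For any flat $A$, the points of $P \cap A$ lie in a single component
$M_A$ of the fixed locus of $T_A$. This component is a minimal
$T$-manifold with fixed point set $P \cap A$. Its weights at $p$ are
the elements of $W_p$ that are parallel to $A$.
\end{lemma}

\begin{proof}
Let $p \in P \cap A$, and let $N$ be the component through $p$. Its
weights at $p$ are those parallel to $A$. By (\ref{eqn:ray}), their
number is $m := \vert P \cap A \vert - 1$. So $N$ has dimension $2m$,
and contains at least $m + 1$ fixed points. All of these lie in
$P \cap A$, since the moment map of $T_A$ is constant on $N$.
\end{proof}

We always equip $M_A$ with the restriction of $L$. Since the
representation of $T_A$ in the tangent spaces to $M$ is constant along
$M_A$, we also obtain:

\begin{corollary}\label{cor:cong}
For any two distinct points $p, q \in P$, the multisets $W_p$ and $W_q$
have the same image in $\ft^*/\bbR (q - p)$.
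\end{corollary}

\subsection{Manifolds of large index}
\label{subsec:large}

The following result is obtained by the method of Hattori \cite{Ha85};
see also \cite{Li23} for circle actions. Note that $M$ is not assumed
to be primitive.

\begin{proposition}\label{prop:large}
Let $M$ be a minimal $T$-manifold of dimension $2n$ and index $\iota$.

\smallskip

\noindent
{\rm (i)} If $\iota > n$, then $W_p = V_p$ for all $p \in P$.

\smallskip

\noindent
{\rm (ii)} If $\iota = n$, then $P$ is symmetric about a point
$o \in \cX \setminus P$; in particular, $n$ is odd. For all $p \in P$,
the multiset $W_p$ is obtained from $V_p$ by replacing $2(o-p)$ with
$o-p$.
\end{proposition}

\begin{proof}
Put $b := \beta/\iota$, with $\beta$ as in (\ref{eqn:sum}), and allow
rational exponents of $t$. Let
$$
y_p := t^{b - p}, \quad e_p := \prod_{w \in W_p} (1 - t^w), \quad
I_k := \sum_{p \in P} \frac{y_p^k}{e_p} \qquad (k \in \bbZ).
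$$
The fixed point formula for the Dolbeault--Dirac operator twisted by
$L^{-k}$ shows that $t^{-kb} I_k \in \bbZ[\cX]$.

Restrict $I_k$ to a generic one-parameter subgroup $\xi$ such that
$\xi(b) \in \bbZ$; this yields a Laurent polynomial in one variable
$z$. Let $\eta_p^+$ (resp.~$\eta_p^-$) be the sum of the numbers
$\vert \xi(w) \vert$ over those $w \in W_p$ for which $\xi(w)$ is
positive (resp.~negative). By (\ref{eqn:sum}), we have
$\iota \, \xi(b - p) = \eta_p^+ - \eta_p^-$. Hence $y_p^k/e_p$ vanishes
at $z = 0$ and at $z = \infty$ to the respective orders
$$
\Big(1 - \frac{k}{\iota}\Big) \eta_p^- + \frac{k}{\iota} \, \eta_p^+,
\qquad
\Big(1 - \frac{k}{\iota}\Big) \eta_p^+ + \frac{k}{\iota} \, \eta_p^-.
$$
For $0 \leq k \leq \iota$, our Laurent polynomial is therefore
constant, and may be evaluated at $z = 0$. No point contributes if
$0 < k < \iota$; only the minimum contributes if $k = 0$, and only the
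maximum if $k = \iota$. Since $\xi$ is arbitrary, we obtain
$$
I_0 = 1, \qquad I_k = 0 \quad (0 < k < \iota), \qquad
I_{\iota} = (-1)^n \quad \text{if } \iota \in \bbZ.
$$

Now fix $p \in P$, and write
$\prod_{q \neq p} (1 - y/y_q) = \sum_{k=0}^n f_k \, y^k$. This
polynomial vanishes at $y_q$ for all $q \neq p$, so that
$$
\sum_{k=0}^n f_k I_k = \frac{1}{e_p} \prod_{v \in V_p} (1 - t^v)
= \prod_{\rho} \psi_{p,\rho}.
$$
By Lemma \ref{lem:psi}, the Newton polytope of the right-hand side is a
sum of segments issuing from the origin. There is one non-trivial
segment on each ray where $W_p$ and $V_p$ differ.

In case (i), the left-hand side is $1$, and hence $W_p = V_p$.

In case (ii), it equals $1 + (-1)^n f_n = 1 + t^{o - p}$, where
$o := \sum_{q \in P} q - n b$. Thus $o \in \cX$. Moreover, $o \neq p$,
since otherwise every $\psi_{p,\rho}$ would be $1$ and their product
would be $2$. So $W_p$ and $V_p$ differ only on the ray $\rho$ spanned
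by $o - p$, and
$$
\psi_{p,\rho} = \frac{1 - t^{2(o-p)}}{1 - t^{o-p}}.
$$
Comparing orders at roots of unity in (\ref{eqn:psi}) yields the
equality of multisets $W_p \cup \{2(o-p)\} = V_p \cup \{o - p\}$. In
particular, $2(o - p) \in V_p$, that is, $2o - p \in P$.
\end{proof}

\section{Standard lines}

\subsection{A criterion}
\label{subsec:crit}

Let $M$ be a minimal $T$-manifold. We say that a line $\Lambda$ is
\emph{standard} if, for each $p \in P \cap \Lambda$, the weights of
$M_{\Lambda}$ at $p$ are the differences $q - p$, where
$q \in P \cap \Lambda$ and $q \neq p$. This property is detected by a
single weight, as in the work of Li \cite{Li23}:

\begin{lemma}\label{lem:long}
Let $p$ and $q$ be the two extreme points of $P \cap \Lambda$. If
$p - q$ is a weight at $q$, then $\Lambda$ is standard.
\end{lemma}

\begin{proof}
Put $v := p - q$ and $2m := \dim M_{\Lambda}$. We apply Lemma
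\ref{lem:iso} to $M_{\Lambda}$. It shows that the weights at $q$ have
the form $\lambda v$ with $0 < \lambda \leq 1$, and those at $p$ have
the form $\lambda v$ with $-1 \leq \lambda < 0$. Moreover, $p$ is the
only point of $P$ in $q + \bbZ_{>0} \, v$. So the same lemma yields a
bijection from the weights at $q$ to those at $p$ which preserves
classes modulo $\bbZ v$.

Under this bijection, each coefficient $\lambda$ drops by a positive
integer, and $v$ is sent to $-v$. Thus, the sum of the $m$ coefficients
drops by at least $m + 1$. In view of (\ref{eqn:sum}), this means that
$\iota(M_{\Lambda}) \geq m + 1$. We conclude by Proposition
\ref{prop:large} (i).
\end{proof}

\begin{lemma}\label{lem:prim}
If a flat $A$ contains a standard line, then $M_A$ is primitive.
\end{lemma}

\begin{proof}
Let $\Lambda \subseteq A$ be standard. Then $d(M_{\Lambda}) = 1$ by
Lemma \ref{lem:first}. Since $M_{\Lambda} \subseteq M_A$, the integer
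$d(M_A)$ divides $d(M_{\Lambda})$.
\end{proof}

\subsection{Edges of the moment polytope}
\label{subsec:edge}

We now show that exotic weights cannot occur along an edge, as soon as
the moment polytope is not a segment.

\begin{proposition}\label{prop:edge}
Let $M$ be a primitive minimal $T$-manifold with $\dim \Delta \geq 2$.
Then every edge of $\Delta$ spans a standard line.
\end{proposition}

\begin{proof}
Let $[p,q]$ be an edge. Choose another edge through $p$, and let $r$ be
the point of $P \setminus \{p\}$ nearest to $p$ on that edge. By Lemma
\ref{lem:first}, $p - r$ is a weight at $r$.

Let $A$ be the plane through $p$, $q$ and $r$. The polygon
$\Delta \cap A$ has $p$ as a vertex, and its two sides through $p$
contain $q$ and $r$ respectively. Hence
$$
P \cap A \subset p + \bbR_{\geq 0} (q - p) + \bbR_{\geq 0} (r - p).
$$
Let $f$ be the linear form on the direction of $A$ such that
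$$
f(q - p) = f(r - p) = 1.
$$
Then $f(s - p) > 0$ for all $s \in P \cap A$ other than $p$.

Since $f(q - r) = 0$, Corollary \ref{cor:cong} applied to $M_A$ shows
that $f$ takes the same values on the weights of $M_A$ at $q$ and at
$r$. As $f(p - r) = -1$, there exists a weight $w$ of $M_A$ at $q$ such
that $f(w) = -1$. By Lemma \ref{lem:iso}, the point $s := q + k w$ lies
in $P \cap A$ for some positive integer $k$. Then $f(s - p) = 1 - k$,
which forces $k = 1$ and $s = p$. Thus $p - q = w$ is a weight at $q$,
and Lemma \ref{lem:long} applies.
\end{proof}

\subsection{Lines through a vertex}
\label{subsec:vertex}

The preceding proposition may be applied to $M_A$, for any plane $A$
containing a standard line. This has the following consequence.

\begin{proposition}\label{prop:vertex}
Let $M$ be a primitive minimal $T$-manifold with $\dim \Delta \geq 3$.
Then each vertex of $\Delta$ lies on at most one non-standard line.
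\end{proposition}

\begin{proof}
Let $p$ be a vertex. Choose $\xi \in \ft$ which is positive on $V_p$,
and consider the finite set
$$
F := \{ v/\xi(v) ~\vert~ v \in V_p \}
$$
in the affine hyperplane $\{\xi = 1\}$. Its points correspond
bijectively to the lines through $p$; we call them standard or
non-standard accordingly.

We claim that \emph{if $z \in F$ is standard and $u \in F$ is not, then
there exists a standard $z' \in F$ such that $u$ lies in the open
segment from $z$ to $z'$.} Indeed, let $A$ be the plane through $p$
with directions $z$ and $u$. By Lemma \ref{lem:prim}, $M_A$ is
primitive. Its moment polytope is a polygon with vertex $p$, and by
Proposition \ref{prop:edge} the two sides through $p$ span standard
lines. These sides correspond to the two extreme points of $F$ on the
affine line through $z$ and $u$. So $u$ is not one of these extreme
points, and we take for $z'$ the one that $u$ separates from $z$. This
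proves the claim.

Now suppose that $F$ contains two distinct non-standard points $u_1$,
$u_2$. Since $\dim \Delta \geq 3$, the edges through $p$ are not
coplanar. By Proposition \ref{prop:edge}, there is thus a standard
point $z_0 \in F$ which is not collinear with $u_1$ and $u_2$. On the
affine plane spanned by these three points, choose coordinates such
that
$$
u_1 = (0,0), \qquad u_2 = (1,0), \qquad z_0 = (0,1).
$$
Among the standard points $(a,h)$ of this plane with $h > 0$, let
$z = (a,h)$ be one for which $a/h$ is largest.

The claim, applied to $z$ and $u_1$, yields a standard point
$z' = - \kappa z$, where $\kappa > 0$. Applied to $z'$ and $u_2$, it
yields a standard point
$$
z'' = u_2 + \kappa' (u_2 - z') =
(1 + \kappa' + \kappa \kappa' a, \ \kappa \kappa' h),
$$
where $\kappa' > 0$. The second coordinate of $z''$ is positive, and
the ratio of its coordinates exceeds $a/h$. This contradicts the choice
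of $z$.
\end{proof}

\section{The classification}

\subsection{Isotropy weights}
\label{subsec:weights}

We first describe the two models. Let $P \subset \cX$ be a set of
$n + 1$ characters. Then $T$ acts on the projective space
$\bbP^n$ of the representation with weights $P$. The fixed points are
indexed by $P$, and the weights at $p$ form the set $V_p$.

Next, assume that $P$ is symmetric about $o \in \cX \setminus P$.
Consider the projective space $\bbP^{n+1}$ of the representation with
weights $P \cup \{o\}$, and the invariant quadric
$$
Q^n := \Big\{ z_o^2 + \sum_{p \in P} z_p \, z_{2o - p} = 0 \Big\}.
$$
Its fixed points are again indexed by $P$. The weights at $p$ are
obtained from $V_p$ by adding $o - p$ and removing $2(o-p)$, the weight
of the normal line. We refer to both kinds of actions as \emph{linear}.

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected symplectic manifold of dimension $2n$,
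equipped with an effective Hamiltonian action of a torus $T$ of rank at
least $3$, having exactly $n+1$ fixed points. Then there exist a linear
action of $T$ on a variety $M_0$, equal to $\bbP^n$ or to $Q^n$ with
$n$ odd, and a bijection $M^T \to M_0^T$ which preserves the multisets
of weights.
\end{theorem}

\begin{proof}
We rescale the symplectic form so that $M$ is primitive; then its index
$\iota$ is an integer. By Proposition \ref{prop:large}, it suffices to
show that $\iota \geq n$. So we assume that
$$
c := n + 1 - \iota
$$
is positive, and we prove that $c = 1$. For $p \in P$, put
$$
\Theta_p := \sum_{v \in V_p} t^v - \sum_{w \in W_p} t^w
\in \bbZ[\cX].
$$
By (\ref{eqn:sum}), there exists $o \in \cX \otimes \bbQ$ such that
\begin{equation}\label{eqn:moment}
\sum_{v \in V_p} v - \sum_{w \in W_p} w = c \, (o - p)
\qquad (p \in P).
\end{equation}

Let $p$ be a vertex of $\Delta$. By Proposition \ref{prop:vertex},
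$W_p$ and $V_p$ differ on at most one ray. In view of Lemma
\ref{lem:psi} and (\ref{eqn:moment}), either $\Theta_p = 0$ and
$o = p$, or $\Theta_p \neq 0$, $o \neq p$, and that ray is spanned by
$o - p$. In the latter case, the line through $p$ and $o$ is
non-standard.

It follows that $o$ lies on no line spanned by an edge of $\Delta$.
Indeed, such an edge would have a vertex distinct from $o$, so its line
would be non-standard, contrary to Proposition \ref{prop:edge}. In
particular, $o$ is not a vertex. Hence we may write, for every vertex
$p$,
$$
\Theta_p = \sum_{\lambda \in \bbQ_{>0}} m_p(\lambda) \,
t^{\lambda (o - p)}, \qquad m_p(\lambda) \in \bbZ.
$$

Next, let $[p,q]$ be an edge of $\Delta$, and $u := q - p$. By
Proposition \ref{prop:edge}, $u$ is a weight at $p$. Since $q$ is the
only point of $P$ in $p + \bbZ_{>0} \, u$, Lemma \ref{lem:iso} shows
that $W_p \equiv W_q$ modulo $\bbZ u$. Clearly, $V_p \equiv V_q$ modulo
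$\bbZ u$ as well. So $\Theta_p$ and $\Theta_q$ have the same image in
$\bbZ[\cX/\bbZ u]$. On the other hand, $o - p$ and $o - q$ have the
same non-zero image in $\ft^*/\bbR u$, so that terms with distinct
values of $\lambda$ remain distinct modulo $\bbZ u$. Therefore
$m_p(\lambda) = m_q(\lambda)$ for all $\lambda$. Moreover, if this
number is non-zero, then
$$
\lambda u = \lambda (o - p) - \lambda (o - q) \in \bbZ u,
$$
that is, $\lambda$ is an integer. As the edge graph of $\Delta$ is
connected, $m(\lambda) := m_p(\lambda)$ is independent of the vertex
$p$.

Suppose that $m(\lambda) \neq 0$. Then, for each vertex $p$, the vector
$\lambda(o - p)$ lies in $V_p$ or in $W_p$. In both cases, we have
$p + \lambda (o - p) \in \Delta$; in the second one, this follows from
Lemma \ref{lem:iso}. Thus, the homothety with centre $o$ and ratio
$1 - \lambda$ maps $\Delta$ into itself. Hence
$\vert 1 - \lambda \vert \leq 1$, and $\lambda$ equals $1$ or $2$.

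Finally, $m(1) + m(2) = 0$ since $\vert V_p \vert = \vert W_p \vert$,
and $m(1) + 2 m(2) = c$ by (\ref{eqn:moment}). So $m(2) = c$. But the
elements of $V_p$ are pairwise distinct, and hence every coefficient of
$\Theta_p$ is at most $1$. This shows that $c = 1$.
\end{proof}

\subsection{Cohomology ring and Chern classes}
\label{subsec:ring}

\begin{corollary}\label{cor:ring}
With the notation of Theorem \ref{thm:main}, there is an isomorphism of
graded rings $H^*(M;\bbZ) \cong H^*(M_0;\bbZ)$ which preserves the
Chern classes. In particular, if $x$ denotes the positive generator of
$H^2(M;\bbZ)$, then
$$
c(M) = (1 + x)^{n+1} \quad \text{or} \quad
c(M) = \frac{(1 + x)^{n+2}}{1 + 2x}.
$$
\end{corollary}

\begin{proof}
The bijection of Theorem \ref{thm:main} also matches the weights of $L$
with those of $\mathcal{O}(1)$. By the localization formula, the
numbers $\int c_j \, x^{n-j}$, where $0 \leq j \leq n$, are the same
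for $M$ and $M_0$. So the isomorphism of rational cohomology rings that
sends $x$ to the hyperplane class preserves the Chern classes.

Write $x^i = N_i \alpha_i$, where $\alpha_i$ generates $H^{2i}(M;\bbZ)$
and $N_i$ is a positive integer. Then $N_i$ divides $N_{i+1}$, and
$N_i N_{n-i} = \int_M x^n$ by Poincar\'e duality. If $M_0 = \bbP^n$,
this integral is $1$, and all $N_i$ equal $1$. If $M_0 = Q^n$, it is
$2$; then $N_i = 1$ for $i < n/2$ and $N_i = 2$ for $i > n/2$. The same
holds for $M_0$, so our isomorphism identifies the integral cohomology
rings.
\end{proof}

\begin{corollary}\label{cor:kahler}
Let $X$ be a compact connected K\"ahler manifold of complex dimension
$n$. Assume that a compact torus of rank at least $3$ acts on $X$
effectively and holomorphically, with exactly $n + 1$ fixed points.
Then $X$ is isomorphic to $\bbP^n$, or to $Q^n$ with $n$ odd.
\end{corollary}

\begin{proof}
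By averaging, we may assume that the K\"ahler form is invariant. As
there are fixed points, the action is Hamiltonian by Frankel's theorem
\cite{Fr59}. Since $b_2(X) = 1$, the positive generator $x$ of
$H^2(X;\bbZ)$ is the class of an ample line bundle. By Corollary
\ref{cor:ring}, either $c_1(X) = (n+1) x$, or $c_1(X) = n x$ and $n$ is
odd. According to Kobayashi and Ochiai \cite{KO73}, these two relations
with an ample class characterize $\bbP^n$ and $Q^n$, respectively.
\end{proof}

\subsection{Actions of smaller rank}
\label{subsec:small}

We conclude with known manifolds which show that the hypothesis on the
rank cannot be weakened.

\begin{examples}\label{ex:small}
1) The Fano threefold $V_5$, and certain Fano threefolds $V_{22}$,
carry Hamiltonian circle actions with four fixed points; see
\cite{To10, Mc09}. Their indices are $2$ and $1$, so they do not have
the Chern classes of $\bbP^3$ or of $Q^3$. Here $\Delta$ is a segment
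which spans a non-standard line. Thus, Proposition \ref{prop:edge}
fails in rank one.

\smallskip

\noindent
2) Let $M$ be the closed orbit of the complex group of type $G_2$ in
the projectivization of its Lie algebra. Then $n = 5$, and a maximal
compact torus has rank $2$ and fixes six points, indexed by the long
roots. The index of $M$ is $3$, so that Theorem \ref{thm:main} and its
corollaries fail in rank two. The polytope $\Delta$ is a hexagon. Its
sides are standard, in agreement with Proposition \ref{prop:edge}, but
none of the three diagonals through a vertex is.
\end{examples}

\end{document}
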